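\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumitem}

\newcommand{\RR}{\mathcal{R}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\nf}{\operatorname{nf}}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{fact}[theorem]{\bf Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{\bf Definition}

\title[Rewriting in relatively hyperbolic groups]{Finite complete rewriting systems for relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{relatively hyperbolic groups, complete rewriting systems, fine graphs, Markov partitions, shadowing}
\subjclass[2020]{20F67, 20F10, 68Q42, 37B65}

\begin{document}
\begin{abstract}
We prove that a finitely generated group which is hyperbolic relative to proper torsion-free subgroups with finite complete rewriting systems has a finite complete rewriting system, and so does each of its subgroups of finite index. In particular, such systems exist for toral relatively hyperbolic groups and for all non-uniform lattices in linear simple Lie groups of rank one.
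\end{abstract}
\maketitle

\section{Introduction}

A finite complete rewriting system, also called a finite convergent presentation, solves the word problem of a group in a particularly direct way. It is a finite list of rules, each replacing one subword by another, such that applying the rules in any order takes every word to its normal form in finitely many steps. Its existence has strong consequences: for instance, the group is of type $F_\infty$ (see \cite{Bro}). Such systems are hard to construct, since a rule sees only a bounded part of a word and may be applied whatever the rest looks like. Le Chenadec finds them for surface groups in \cite{LeC}. Groves and Smith show that the class of groups admitting them is closed under extensions and under passing to overgroups of finite index, so it contains the virtually polycyclic groups (see \cite{GrSm} and \cite[Section 2]{GrLi}). Hermiller and Meier show in \cite{HeMe} that it is closed under graph products. Hermiller and Shapiro treat closed geometric $3$-manifolds in \cite{HeSh}, assuming virtual fibering in the hyperbolic case. Recently, Gray and Linton \cite{GrLi} have constructed systems for graphs of free groups, with applications to free-by-cyclic, one-relator and $3$-manifold groups. Subgroups of finite index are a long-standing difficulty. Pride and Wang show in \cite{PrWa} that such a subgroup inherits a system after taking its free product with a free group.

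Relatively hyperbolic groups are expected to inherit the algorithmic properties of their peripheral subgroups; see \cite{AnCi} for languages of geodesics and biautomatic structures. As far as we know, this has been open for finite complete rewriting systems. The closest result is due to Brittenham, Hermiller and Susse \cite{BHS}. They obtain autostackability, a strictly weaker property, when the peripheral subgroups are shortlex biautomatic over every finite ordered generating set. That hypothesis already excludes the Heisenberg group, which is not automatic (see \cite{Eps}).

We solve the problem for all torsion-free peripheral subgroups, with no assumption on their geometry. Say that $P$ \emph{stably} has a finite complete rewriting system if $P*F$ has one for some free group $F$ of finite, possibly zero, rank.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group which is hyperbolic relative to proper torsion-free subgroups $P_1,\ldots,P_r$. If each $P_i$ has, or just stably has, a finite complete rewriting system, then $G$ has a finite complete rewriting system.
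\end{theorem}

The group $G$ itself may have torsion. We do not know whether torsion can be allowed in the $P_i$. The degenerate case $r=0$, which is \cite[Problem 2.6]{DDM}, is included. Our subject, however, is the relative case. There the hyperbolic graph is not locally finite, and the peripheral normal forms need not be quasi-geodesic or fellow travel.

A subgroup of finite index in $G$ is hyperbolic relative to finitely many subgroups, each of finite index in a conjugate of some $P_i$ (see \cite{Hru}). Since the hypothesis of Theorem~\ref{thm:main} is stable, the theorem of Pride and Wang gives the following.

\begin{corollary}
If $G$ is as in Theorem~\ref{thm:main} and each $P_i$ has a finite complete rewriting system, then every subgroup of finite index in $G$ has one.
\end{corollary}

The next corollary combines Theorem~\ref{thm:main} with the results of Groves and Smith. For the relative hyperbolicity of the examples see \cite{Bow,Far,HrKl}; those in (1) are virtually torsion-free by Selberg's lemma.

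\begin{corollary}
Every finitely generated virtually torsion-free group which is hyperbolic relative to virtually polycyclic subgroups has a finite complete rewriting system. This applies to
\begin{enumerate}
\item lattices, and more generally finitely generated geometrically finite subgroups, in linear simple Lie groups of real rank one;
\item fundamental groups of complete manifolds of finite volume and pinched negative curvature;
\item toral relatively hyperbolic groups, and torsion-free groups acting geometrically on $\mathrm{CAT}(0)$ spaces with isolated flats.
\end{enumerate}
\end{corollary}

The method shares its local-to-global viewpoint with Doucha's proof \cite{Dou} that a hyperbolic group acts on its boundary with the shadowing property. There a pseudo-orbit prescribes a direction at each group element, and these directions are only locally compatible. Finite segments following them are glued into a quasi-geodesic, whose endpoint traces the whole pseudo-orbit. We apply a similar argument to a hypothetical infinite sequence of rewritings. Each rewriting steers a path towards a nearby vertex instead of its true endpoint. By gluing segments we show that the true endpoint eventually traces all these local choices exactly, and this forces the sequence to stop.

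Several ideas are borrowed. The atoms that we use were introduced for hyperbolic groups by Belk, Bleak and Matucci \cite{BBM}, and the finiteness of their types goes back to Cannon \cite{Can}. We extend it to Bowditch's fine graphs \cite{Bow}, using angles as in Dahmani \cite{Dah06}. Our normal form comes from a Markov partition in the spirit of Bowen and Series \cite{BoSe}. The last step of the termination proof is related to the normalizations of Dehornoy and Guiraud \cite{DeGu}.\medskip

Section~\ref{sec:prelim} fixes the terminology. In Section~\ref{sec:tools} we reduce to a single peripheral subgroup and prove the geometric lemmas. The rewriting system is constructed and shown to be complete in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Metric geometry}
Graphs are simplicial and connected, all points are vertices, $d$ is the graph metric, and $B(o,n)$ is the closed ball. The Gromov product is
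\[(x|y)_w:=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big).\]
We often use that $(x|y)_w+(w|y)_x=d(w,x)$. We say that $w$ \emph{lies between} $x$ and $y$ if $(x|y)_w=0$. For a hyperbolic graph there is an integer $\delta\geq1$ with the following properties (see \cite[Chapter III.H]{BrHa}).
\begin{enumerate}[label=(H\arabic*)]
\item $(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta$.
\item On geodesics from $w$ to $x$ and to $y$, the vertices at distance $j\leq(x|y)_w$ from $w$ are at most $\delta$ apart.
\item Every geodesic from $x$ to $y$ has a vertex within $(x|y)_w+\delta$ of $w$.
\item Every vertex on a side of a geodesic triangle is within $\delta$ of a vertex on one of the other two sides.
\end{enumerate}
A graph is \emph{fine} if, for every $L$, each edge lies on only finitely many circuits (embedded cycles) of length at most $L$.

\begin{definition}
Let $G$ be generated by a finite symmetric set $S$ and let $P_1,\ldots,P_r$ be subgroups. The \emph{coned-off Cayley graph} is the Cayley graph together with one new vertex for each coset $gP_i$, joined to all elements of that coset. The group $G$ is \emph{hyperbolic relative to} $P_1,\ldots,P_r$ if this graph is hyperbolic and fine.
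\end{definition}

See \cite{Hru} for the equivalence with the other usual definitions. By \cite{OsMem}, the $P_i$ are finitely generated, finite ones may be removed from the list, and each $P_i$ is \emph{almost malnormal}, i.e.\ $P_i\cap gP_ig^{-1}$ is finite for $g\notin P_i$. An element of infinite order is \emph{loxodromic} if it is not conjugate into any $P_i$.

\subsection{Rewriting in groups}
\begin{definition}
A \emph{rewriting system} over an alphabet $A$ is a set $\RR$ of rules $u\to v$ with $u,v\in A^*$. Applying such a rule replaces a word $w_1uw_2$ by $w_1vw_2$. A word is \emph{irreducible} if no rule applies to it. The system is \emph{terminating} if there is no infinite sequence of applications of rules.

A group $G$ \emph{has a finite complete rewriting system} if there are a finite alphabet $A$, a monoid homomorphism $A^*\to G$ and a finite terminating system over $A$ such that the two sides of each rule have the same value in $G$, and every element of $G$ is the value of exactly one irreducible word.
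\end{definition}

This is equivalent to the usual definition by termination and confluence. The class of such groups is closed under finite free products (see \cite{HeMe}).

\section{Peripheral subgroups, angles and atoms}\label{sec:tools}
\subsection{Merging the peripheral subgroups}
We need two known results.

\begin{fact}[{\cite[Theorem 0.1]{Dah03}, \cite[Theorem 1.2]{OsHNN}}]\label{fact:HNN}
Let $H$ be finitely generated and hyperbolic relative to $H_1,\ldots,H_m,K$, and let $\iota:K\to H_1$ be an injective homomorphism. Then the HNN extension $\langle H,t\mid t^{-1}xt=\iota(x),\ x\in K\rangle$ is hyperbolic relative to $H_1,\ldots,H_m$.
\end{fact}

\begin{fact}\label{fact:Osin}
Let $\Gamma$ be hyperbolic relative to $Q$. Let $H\leq\Gamma$ be a subgroup which is not virtually cyclic, contains a loxodromic element, and normalizes no non-trivial finite subgroup of $\Gamma$. Then for all $s_1,\ldots,s_m\in\Gamma$ there are $h_1,\ldots,h_m\in H$ such that $Q$ embeds in $\Gamma/\langle\!\langle s_1h_1,\ldots,s_mh_m\rangle\!\rangle$, and this quotient is hyperbolic relative to the image of $Q$.
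\end{fact}

This is Osin's small cancellation theorem \cite[Theorem 2.4]{OsSC}, with the relators that its proof adds; see also \cite[Section 2]{BeOs}. By \cite[Lemma 3.3 and Proposition 3.4]{AMO}, the conditions on $H$ say that it is suitable in the sense of \cite{OsSC}.

\begin{proposition}\label{prop:merge}
Let $G$ be finitely generated and hyperbolic relative to infinite proper torsion-free subgroups $P_1,\ldots,P_r$, where $r\geq1$. Let $F$ be a free group of finite rank. Then $G$ is hyperbolic relative to a single subgroup isomorphic to $Q:=P_1*\cdots*P_r*F$.
\end{proposition}
\begin{proof}
The group $G*Q$ is hyperbolic relative to $Q$ and the subgroups $P_i\leq G$. Add $r$ stable letters, the $i$-th conjugating $P_i\leq G$ to its copy in $Q$. By Fact~\ref{fact:HNN}, the resulting group $\Gamma$ is hyperbolic relative to $Q$. Eliminating the copies of the $P_i$ from its presentation shows that $\Gamma=G*F'$, where $F'$ is free on a finite basis $s_1,\ldots,s_m$.

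We check that Fact~\ref{fact:Osin} applies to $H=G$. The subgroup $P_1$ is infinite, proper and almost malnormal, so it has infinite index and $G$ is not virtually cyclic. By \cite[Corollary 4.5]{OsEl}, an infinite group hyperbolic relative to proper subgroups has a loxodromic element. Let $g$ be one for $G$. The group $\Gamma$ splits as a graph of groups with vertex groups $G,Q$ and edge groups $1,P_1,\ldots,P_r$. If $g$ were conjugate into $Q$, it would fix an edge of the Bass--Serre tree at the vertex stabilized by $G$, and so would be conjugate in $G$ into some $P_i$. Hence $g$ is loxodromic in $\Gamma$.

Finally, a finite subgroup of $\Gamma$ normalized by $G$ is centralized by a subgroup of finite index in $P_1$. By almost malnormality it lies in the conjugate of $Q$ containing $P_1$. Since $Q$ is torsion-free, it is trivial.

In the quotient provided by Fact~\ref{fact:Osin}, each relator merely identifies a free generator $s_j$ with an element of $G$. So the quotient is isomorphic to $G$.
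\end{proof}

To prove Theorem~\ref{thm:main} we may discard the trivial $P_i$. If some remain, we choose $F$ so that $Q$ has a finite complete rewriting system and apply Proposition~\ref{prop:merge}. If none remains, $G$ is hyperbolic relative to the trivial subgroup. Thus for the rest of the paper we may assume that \emph{$G$ is hyperbolic relative to one torsion-free subgroup $P\neq G$ which has a finite complete rewriting system}.

\subsection{Geometry of angles}
Let $Y$ be the graph with vertex set $G/P$ in which $gP$ is adjacent to $gsP$ for all $g\in G$ and $s\in S\setminus P$. We write $Y$ also for its vertex set, and $*$ for the vertex $P$. The graph $Y$ is quasi-isometric to the coned-off Cayley graph, so it is hyperbolic, and we fix $\delta$ for it. It is a subgraph of the graph obtained from the coned-off Cayley graph by joining the ends of all arcs $gP,g,gs,gsP$. Each edge lies on only finitely many of these arcs, so $Y$ is fine by \cite[Lemma 2.3]{Bow}.

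The group $G$ is transitive on vertices and has finitely many orbits of edges. Being almost malnormal and torsion-free, $P$ acts freely on $Y\setminus\{*\}$. In particular it acts freely, with finitely many orbits, on the neighbors of $*$. Choose a $P$-invariant metric with finite balls on these neighbors, and transport it by $G$ to the neighbors of every vertex.

\begin{definition}
For $x\neq v$, let $D_v(x)$ be the set of neighbors of $v$ lying between $v$ and $x$. For $x,y\neq v$, the \emph{angle} at $v$ is
\[\angle_v(x,y):=\diam\big(D_v(x)\cup D_v(y)\big),\]
measured in the chosen metric. Writing $\angle_v(x,y)$ always presupposes that $x,y\neq v$.
\end{definition}

Angles are $G$-invariant and satisfy the triangle inequality.

\begin{lemma}\label{lem:angle}
There is $\theta>0$ such that $\angle_v(x,y)\leq\theta$ whenever some geodesic from $x$ to $y$ avoids $v$. In particular, $D_v(x)$ is finite, of diameter at most $\theta$.
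\end{lemma}
\begin{proof}
Let $\gamma$ be such a geodesic. Let $\alpha$ and $\beta$ be geodesics from $v$ to $x$ and to $y$, passing through given $b\in D_v(x)$ and $b'\in D_v(y)$. By (H4), the vertex of $\alpha$ at distance $\min\{3\delta,d(v,x)\}$ from $v$ is joined to $\beta\cup\gamma$ by a path of length at most $\delta$ avoiding $v$. The same holds with $\alpha$ and $\beta$ exchanged. If both paths end on $\gamma$, their ends are at most $8\delta$ apart along $\gamma$. In every case, $b$ and $b'$ are joined by a path of length at most $16\delta$ avoiding $v$.

So either $b=b'$, or the edges $vb$ and $vb'$ lie on a circuit of length at most $16\delta+2$. By fineness there are finitely many orbits of such triples $(v,b,b')$, which bounds $\angle_v(b,b')$.
\end{proof}

Thus if $\angle_v(w,x)>\theta$, every geodesic from $w$ to $x$ passes through $v$, and
\begin{equation}\label{eq:cut}
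d(w,x)=d(w,v)+d(v,x),\qquad D_w(x)=D_w(v).
\end{equation}

\begin{lemma}\label{lem:cut}
If $\angle_v(o,x)>2\theta$, then \eqref{eq:cut} holds for every $w\neq v$ with $d(o,w)\leq d(o,v)$.
\end{lemma}
\begin{proof}
A geodesic from $o$ to $w$ avoids $v$, so $\angle_v(o,w)\leq\theta$ and $\angle_v(w,x)>\theta$.
\end{proof}

\subsection{Atoms and their finite description}
\begin{definition}
Two vertices $x,y$ \emph{agree on} $Z\subseteq Y$ if $d(w,x)-d(w,y)$ does not depend on $w\in Z$. A set of vertices is \emph{determined by} $Z$ if it is a union of classes of this equivalence relation. For $o\in Y$ and $n\geq1$, an \emph{$(o,n)$-atom} is a class of the relation of agreeing on $B(o,n)$, restricted to the vertices at distance at least $n$ from $o$.
\end{definition}

By the triangle inequality, a finite set $Z$ determines only finitely many sets. Let $T$ be an $(o,n)$-atom. The definition and Lemma~\ref{lem:cut} give the following.
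\begin{enumerate}[label=(A\arabic*)]
\item If $d(o,y)\leq n$, then $y$ lies between $o$ and $t$ either for all $t\in T$ or for none. If $d(o,y)<n$, then $D_y$ is constant on $T$.
\item If $d(o,y)\geq n$ and $\angle_y(o,t)>2\theta$, then $y$ and $t$ belong to the same $(o,n)$-atom, and $d(o,y)<d(o,t)$.
\end{enumerate}

Although balls are infinite, each atom is described by a bounded amount of data.

\begin{proposition}\label{prop:atoms}
There is a $G$-equivariant assignment of a finite set $Z_0(e)\subseteq Y$ to each directed edge $e$ with the following property. If $T$ is an $(o,n)$-atom and $e$ is the $n$-th edge of a geodesic from $o$ to a vertex of $T$, then $T$ is determined by $Z_0(e)$.
\end{proposition}
\begin{proof}
For $e=(v^-,v)$, let $Z_0(e)$ consist of $v$, of its neighbors $v'$ with $\angle_v(v^-,v')\leq\theta$, and of the vertices of all circuits of length at most $36\delta$ through one of these edges $vv'$. It is finite by fineness. Let $T$ and $e$ be as in the statement. Write $|x|:=d(o,x)$, $B:=B(o,n)$ and $Z_0:=Z_0(e)$.\medskip

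\noindent{\bf Claim.} \emph{Suppose that $v$ lies between $o$ and $t$, that $|t|>n$ and that $d(t,t')\leq1$. If $|w|=n$ and some geodesic $\beta$ from $w$ to $t'$ meets $B$ only in $w$, then $w\in Z_0$.}\smallskip

Assume $w\neq v$. By (H3), $(w|t')_o\geq n-\delta$, so $(w|t)_o\geq n-2\delta$. Descend from $v$ and from $w$ along geodesics to distance $\max\{0,n-2\delta\}$ from $o$, and cross using (H2). This joins $v$ to $w$ by a path of length at most $5\delta$ whose inner vertices $y$ satisfy $|y|<n$.

Next we join $v$ to $w$ by a path of length at most $31\delta$ whose inner vertices satisfy $|y|>n$. Let $\alpha$ be a geodesic from $v$ to $t$. If $d(v,t)\leq12\delta$, follow $\alpha$, pass to $t'$ and return along $\beta$. Otherwise let $p\in\alpha$ satisfy $d(v,p)=8\delta$. By (H4), $p$ is within $2\delta$ of another side of the quadrilateral $v,t,t',w$. That side must be $\beta$, because $d(v,w)\leq5\delta$ and $d(p,t)>4\delta$. So we follow $\alpha$ to $p$, cross to $\beta$ and return to $w$.

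The two paths yield a circuit of length at most $36\delta$ which contains $w$ and an edge from $v$ to $D_v(o)$. Since $v^-\in D_v(o)$, the claim follows.\medskip

We now show that $v$ lies between $o$ and a vertex $t$ if and only if
\begin{equation}\label{eq:cone}
|w|+d(w,t)\geq n+d(v,t)\quad\text{for all }w\in Z_0.
\end{equation}
Necessity is the triangle inequality. Suppose that $v$ is not between $o$ and $t$. Let $t'$ be the first vertex on a geodesic from $v$ to $t$ with $|t'|<n+d(v,t')$, and let $t''$ be its predecessor. If $t''=v$, then $|t'|\leq n$, so $w:=t'$ belongs to $Z_0$ by Lemma~\ref{lem:angle}. Otherwise $|t''|>n$ and $|t'|\geq n$. In that case let $w$ be the vertex with $|w|=n$ on a geodesic from $o$ to $t'$. It belongs to $Z_0$ by the claim, applied to $t''$ and $t'$. In both cases
\[|w|+d(w,t)\leq|t'|+d(t',t)<n+d(v,t),\]
so \eqref{eq:cone} fails.

Finally, suppose that $v$ lies between $o$ and $t$, and let $b\in B$. The last vertex in $B$ of a geodesic from $b$ to $t$ belongs to $Z_0$. This is clear if $t=v$, and otherwise it is the claim with $t'=t$. Hence
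\begin{equation}\label{eq:min}
d(b,t)=\min\{d(b,w)+d(w,t)\colon w\in Z_0\cap B\}.
\end{equation}
Let $x\in T$ and let $t$ agree with $x$ on $Z_0$. By (A1) and \eqref{eq:cone}, $v$ lies between $o$ and each of $x,t$. By \eqref{eq:min}, $t$ agrees with $x$ on $B$. So $t\in T$.
\end{proof}

Consequently the pairs $(e,T)$ as in Proposition~\ref{prop:atoms} form finitely many $G$-orbits, even when $n$ varies. We fix an integer $k$ such that $d(v,T)\leq k$ for all of them, where $v$ is the terminal vertex of $e$. By (A1), $v$ lies between $o$ and every vertex of $T$. So if $c$ is a vertex of $T$ nearest to $o$, then $d(v,c)\leq k$, and for all $t\in T$
\begin{equation}\label{eq:center}
d(o,c)\leq n+k,\qquad (o|t)_c\leq k,\qquad (c|t)_o\geq n.
\end{equation}

The last lemma of this section says that an atom looks the same from every vertex situated roughly in the direction of $o$.

\begin{lemma}\label{lem:view}
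Let $T$ be an $(o,n)$-atom and let $x$ be a vertex of $T$ nearest to $o$.
\begin{enumerate}
\item If $(w|o)_x\geq k+3\delta$, then $d(w,t)-d(w,x)=d(o,t)-d(o,x)\geq0$ for all $t\in T$.
\item Suppose that $(b|o)_x\geq k+4\delta$ and $d(b,y)<d(b,x)$. Then $y\notin T$. If moreover $\angle_y(b,t)>3\theta$ for some $t\in T$, then $D_y$ is constant on $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:center}, $(w|x)_o\leq n-3\delta$ and $(x|t)_o\geq n$. So $(w|t)_o\leq n-2\delta$ by (H1). By (H3), geodesics from $w$ to $t$ meet $B(o,n)$. Thus, for every $t\in T$, the distance $d(w,t)$ is the minimum of $d(w,w')+d(w',t)$ over $w'\in B(o,n)$. The statement follows.

(2) Part (1) with $w=b$ gives $y\notin T$. If $y$ lies between $b$ and $o$, then $(y|o)_x\geq(b|o)_x$. So (1) applies to $y$ and to all its neighbors, and $D_y$ is constant on $T$. Otherwise $\angle_y(b,o)\leq\theta$, and hence $\angle_y(o,t)>2\theta$. Since $y\notin T$, (A2) gives $d(o,y)<n$, and we conclude by (A1).
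\end{proof}

\section{A complete rewriting system for $G$}\label{sec:main}

We now prove Theorem~\ref{thm:main}. We define an equivariant map $f$ such that $f(o,x)$ is the next vertex on the way from $o$ to $x$. The field $f(\cdot,x)$ plays the role of the directed systems of geodesics of \cite{Dou}. First we show that the paths following such a field are recognized by their consecutive triples, and that only finitely many orbits of triples are forbidden. This gives the rules. Then we prove termination by the tracing argument outlined in the introduction.\medskip

We begin with the constants. Put
\[M:=3k+10\delta.\]
For a directed edge $e$, consider all edge paths which start with $e$, have at most $M+1$ further edges, and in which consecutive edges make angles at most $9\theta$. Let $Z(e)$ consist of $Z_0(e)$ and the vertices of these paths. It is finite and depends equivariantly on $e$. Choose an integer $n\geq M$ and a number $\Theta\geq8\theta$ such that
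\begin{equation}\label{eq:const}
d(c,w)\leq n,\qquad \angle_y(c,w)\leq\Theta-\theta
\end{equation}
for all $e$, all $c,w\in Z(e)$ and all $y\neq c,w$. This is possible since there are finitely many orbits of edges, and the angle exceeds $\theta$ only when $y$ lies on a fixed geodesic from $c$ to $w$.

The stabilizer of a pair $(o,T)$, where $T$ is an $(o,n)$-atom, acts freely on the finite set $D_o(t)$, $t\in T$. It is therefore finite, and trivial because $P$ is torsion-free. So we can choose equivariantly in each $(o,n)$-atom a vertex nearest to $o$. We call it the \emph{center} of the atom.\medskip

\noindent{\bf Construction.} For $0<d(o,y)\leq n+M$ put
\[C(o,y):=\begin{cases}
\{y\}\cup\{x\colon\angle_y(o,x)>\Theta\}&\text{if }d(o,y)<n,\\
\{y\}\cup\{x\colon\angle_y(o,x)>8\theta\}&\text{if }d(o,y)\geq n.
\end{cases}\]
Call $y$ a \emph{stop} of $(o,x)$ if $x\in C(o,y)$. The stops lie on every geodesic from $o$ to $x$. For $x\neq o$ we define $f(o,x)$ as follows.
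\begin{enumerate}
\item If $(o,x)$ has a stop, then $f(o,x)$ is the stop nearest to $o$.
\item Otherwise $d(o,x)>n+M$, and $f(o,x)$ is the center of the $(o,n)$-atom containing $x$.
\end{enumerate}
A pair $(o,c)$ is a \emph{step} if $f(o,c)=c$, and its \emph{cell} is
\[U(o,c):=\{x\neq o\colon f(o,x)=c\}.\]

Let us check that $(o,f(o,x))$ is always a step. If $y$ is a stop of $(o,x)$, then by Lemma~\ref{lem:cut} the pairs $(o,x)$ and $(o,y)$ have the same stops before $y$. This settles case (1), and shows that $C(o,c)\subseteq U(o,c)$ for every step.

In case (2), let $T$ be the atom and $c$ its center. By (A1), no pair $(o,t)$ with $t\in T$ has a stop at distance less than $n$ from $o$. By (A2), all stops of these pairs then lie in $T$. Since $c$ is nearest to $o$ and $d(o,c)\leq n+k$, the only stop of $(o,c)$ is $c$. So $(o,c)$ is a step, and we also see that
\begin{equation}\label{eq:cell}
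U(o,c)=T\setminus\bigcup\{C(o,y)\colon y\in T\setminus\{c\},\ (o,y)\text{ is a step}\}.
\end{equation}
For all steps not arising from case (2), $U(o,c)=C(o,c)$.

Thus the cells of the steps from $o$ partition $Y\setminus\{o\}$. If $d(o,c)<n$, then $U(o,c)=C(o,c)$. If $d(o,c)\geq n$, then $U(o,c)$ is contained in an $(o,n)$-atom.

A \emph{turn} is a triple $(o,c,y)$ such that $(o,c)$ and $(c,y)$ are steps. It is \emph{legal} if $y\in U(o,c)$, and \emph{illegal} otherwise.

\begin{proposition}\label{prop:Markov}
For every turn $(o,c,y)$, the cell $U(c,y)$ is either contained in $U(o,c)$ or disjoint from it. There are finitely many $G$-orbits of steps, and each step begins only finitely many illegal turns.
\end{proposition}
\begin{proof}
Suppose first that $d(o,c)<n$. Whether $x\neq c$ belongs to $U(o,c)=C(o,c)$ depends only on $D_c(x)$. By Lemma~\ref{lem:cut} or by (A1), $D_c$ is constant on $U(c,y)$, as required.

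Suppose now that $d(o,c)\geq n$. Let $T$ be the $(o,n)$-atom of $c$ and let $e$ be the $n$-th edge of a geodesic from $o$ to $c$. We show that $c\in Z(e)$ and that $U(o,c)$ is determined by $Z(e)$. Let $(o,b)$ be any step with $b\in T$. By (A1), some geodesic from $o$ to $b$ contains $e$. From $e$ onwards its angles are at most $8\theta$, since $(o,b)$ has no stop before $b$. Let $b^-$ be its penultimate vertex. Then $Z(e)$ contains $b$, and also the set $E$ of neighbors $b'$ of $b$ with $\angle_b(b^-,b')\leq9\theta$.

Put $D_b(b):=\emptyset$. As $b^-\in D_b(o)$ and $\diam D_b(x)\leq\theta$, we have $x\notin C(o,b)$ if and only if
\[D_b(x)\cap E\neq\emptyset\quad\text{and}\quad\diam\big(D_b(o)\cup(D_b(x)\cap E)\big)\leq8\theta.\]
Hence $C(o,b)$ is determined by $Z(e)$. By Proposition~\ref{prop:atoms} and \eqref{eq:cell}, so is $U(o,c)$.

It remains to see that all vertices of $U(c,y)$ agree on $Z(e)$. If $d(c,y)\geq n$, they lie in one $(c,n)$-atom, and $Z(e)\subseteq B(c,n)$ by \eqref{eq:const}. If $d(c,y)<n$, let $x\in U(c,y)\setminus\{y\}$ and $w\in Z(e)\setminus\{y\}$. Then $\angle_y(c,x)>\Theta$, so $\angle_y(w,x)>\theta$ by \eqref{eq:const}. By \eqref{eq:cut}, $x$ agrees with $y$ on $Z(e)$. This proves the first statement.

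A geodesic joining the two vertices of a step has length at most $n+M$ and angles at most $\Theta$. So only finitely many steps have such a geodesic with a given first edge, and there are finitely many orbits of steps. If $(o,c,y)$ is illegal, then $y\notin C(o,c)$, so $\angle_c(o,y)\leq\Theta$. This leaves finitely many first edges for $(c,y)$.
\end{proof}

A \emph{route} is a sequence $v_0,\ldots,v_m$ in which consecutive vertices form steps. We always have
\begin{equation}\label{eq:descent}
d(f(o,x),x)<d(o,x).
\end{equation}
For a stop this is clear, and for a center it follows from \eqref{eq:center} and $n>2k$. So iterating $f(\cdot,x)$ from $o$ gives a route $\nu(o,x)$ ending at $x$. We let $\nu(o,o)$ consist of the single vertex $o$.

The route $\nu(o,x)$ is the only route from $o$ to $x$ all of whose turns are legal. Indeed, the cells of its steps all contain $x$, so its turns are legal by Proposition~\ref{prop:Markov}. Conversely, along a route with legal turns the cells decrease, so they all contain its last vertex.\medskip

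\noindent{\bf The rules.} Let $\RR_P$ be a finite complete rewriting system for $P$ over an alphabet $A_P$, and let $\bar p$ be the irreducible word for $p\in P$. Since $P$ acts freely on $Y\setminus\{*\}$, there is a finite set $A\subseteq G$ such that $(p,a)\mapsto(*,pa*)$ is a bijection from $P\times A$ onto the set of steps from $*$. Our alphabet is $A\sqcup A_P$.

Every word has the form $w_0a_1w_1\cdots a_mw_m$ with $a_i\in A$ and $w_i\in A_P^*$. If $p_i$ is the value of $w_i$, the word traces the route
\[v_0=*,\qquad v_i=p_0a_1\cdots p_{i-1}a_i*.\]
Conversely, given $g\in G$ and a route from $*$ to $g*$, exactly one word with value $g$ and all $w_i$ irreducible traces it. Indeed, the steps determine the pairs $(p_{i-1},a_i)$ one after another, and then $g$ determines $p_m$. Let $\nf(g)$ be this word for the route $\nu(*,g*)$.

Let $\RR$ consist of $\RR_P$ and of the rules
\begin{equation}\label{eq:rules}
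a\,\bar p\,a'\to\nf(apa')
\end{equation}
for all $a,a'\in A$ and $p\in P$ such that the turn $(*,a*,apa'*)$ is illegal. By Proposition~\ref{prop:Markov}, $\RR$ is finite. A word is irreducible if and only if all $w_i$ are irreducible and all turns of its route are legal, that is, if and only if it equals $\nf(g)$ for its value $g$.

The rules of $\RR_P$ do not change the route. A rule \eqref{eq:rules} replaces an illegal turn $(v_{i-1},v_i,v_{i+1})$ by $\nu(v_{i-1},v_{i+1})$. We call this a \emph{move at} $v_i$. Since $\RR_P$ terminates, Theorem~\ref{thm:main} follows from the next proposition.

\begin{proposition}\label{prop:termination}
There is no infinite sequence of moves.
\end{proposition}

Its proof uses two lemmas. Let $c=f(u,x)\neq x$. If $c$ is a stop of $(u,x)$, then
\begin{equation}\label{eq:I}
\angle_c(u,x)>8\theta.
\end{equation}
If $(u,x)$ has no stop, then \eqref{eq:center} and $d(u,x)>n+M$ give
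\begin{equation}\label{eq:II}
(u|x)_c\leq k,\qquad d(c,u)\geq2k+10\delta,\qquad d(c,x)\geq2k+10\delta.
\end{equation}

For distinct vertices $w,c,p$, say that $(c,p)$ \emph{recedes from} $w$ if one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $c$ lies between $w$ and $p$, and $D_w(c)=D_w(p)$;
\item $(w|p)_c\leq k+\delta$, $d(c,p)\geq2k+10\delta$ and $\angle_w(c,p)\leq2\theta$.
\end{enumerate}
In both cases $d(w,p)>d(w,c)$. In case (b) we even have
\begin{equation}\label{eq:gain}
d(w,p)\geq d(w,c)+8\delta,\qquad d(w,p)\geq k+9\delta.
\end{equation}

\begin{lemma}\label{lem:recede}
Let $c=f(u,x)\neq x$ and $w\neq c$. Then $(c,u)$ or $(c,x)$ recedes from $w$.
\end{lemma}
\begin{proof}
If $c$ is a stop, then by \eqref{eq:I} we have $\angle_c(w,p)>\theta$ for some $p\in\{u,x\}$, and \eqref{eq:cut} gives (a).

Otherwise $c$ is the center of the $(u,n)$-atom of $x$, and \eqref{eq:II} holds. By (H1), $(w|p)_c\leq k+\delta$ for some $p\in\{u,x\}$. If $d(w,c)>k+\delta$, then $w$ is not between $c$ and $p$. So $\angle_w(c,p)\leq\theta$, and (b) holds.

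If $d(w,c)\leq k+\delta$, then $w\neq u,x$, and the bound on $(w|p)_c$ holds for both choices of $p$. When $d(u,w)<n$, (A1) gives $D_w(c)=D_w(x)$, and we take $p=x$. When $d(u,w)\geq n$, we take $p=u$. Here $\angle_w(u,c)\leq2\theta$, since otherwise, by (A2), $w$ would be a vertex of the atom nearer to $u$ than its center.
\end{proof}

The second lemma glues receding segments into an almost geodesic path. The errors do not depend on the number of segments.

\begin{lemma}\label{lem:glue}
Let $x_0,\ldots,x_m$ be vertices different from $w$ such that each $(x_j,x_{j+1})$ recedes from $w$. Then
\[(w|x_m)_{x_0}\leq k+2\delta\quad\text{and}\quad\angle_w(x_0,x_m)\leq3\theta.\]
\end{lemma}
\begin{proof}
We prove $(w|x_m)_{x_j}\leq k+2\delta$ by downward induction, the case $j=m$ being trivial. If $(x_j,x_{j+1})$ satisfies (a), then $(w|x_m)_{x_j}\leq(w|x_m)_{x_{j+1}}$ by the triangle inequality. If it satisfies (b), then $(x_j|x_{j+1})_w\geq d(w,x_j)-k-\delta$. By the inductive hypothesis and \eqref{eq:gain}, also
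\begin{equation}\label{eq:tail}
(x_{j+1}|x_m)_w\geq d(w,x_{j+1})-k-2\delta>\max\{0,d(w,x_j)-k-\delta\}.
\end{equation}
So (H1) gives $(x_j|x_m)_w\geq d(w,x_j)-k-2\delta$, which is the required bound.

If all pairs satisfy (a), then $D_w(x_0)=D_w(x_m)$ and the angle is at most $\theta$. Otherwise let $(x_j,x_{j+1})$ be the first pair that does not. Then $D_w(x_0)=D_w(x_j)$ and $\angle_w(x_j,x_{j+1})\leq2\theta$. Moreover $\angle_w(x_{j+1},x_m)\leq\theta$ by \eqref{eq:tail} and Lemma~\ref{lem:angle}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:termination}]
Suppose there is an infinite sequence of moves. We follow the entries of the route as individuals and call them \emph{nodes}. Different nodes may sit at the same vertex, and in formulas a node stands for its vertex.

We split a move at $v_i$ into elementary operations. First the node $v_i$ is deleted. If $v_{i-1}$ and $v_{i+1}$ sit at the same vertex, we also delete one of them which is not an end of the route. (They are not both ends, since then no further move would be possible.) Otherwise the inner vertices of $\nu(v_{i-1},v_{i+1})$ are inserted one by one from left to right. Thus each inserted node is $c=f(u,x)\neq x$, where $u$ and $x$ are the nodes next to it at the moment of its insertion. We call them its \emph{left} and \emph{right parent}. Time is counted in elementary operations.\medskip

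\noindent{\bf Claim 1.} \emph{We may assume that every node other than the two ends is eventually deleted.}\smallskip

Call a node \emph{permanent} if it is never deleted. The ends are permanent. After the $j$-th move, the permanent nodes then present cut the route into intervals. Let $I_j$ be the leftmost one inside which infinitely many moves will occur, taken with its two ends. Then $I_{j+1}$ lies between the ends of $I_j$.

For $w\in Y$, let $m_j(w)>0$ be the largest distance from $w$ to a node of $I_j$. By Lemma~\ref{lem:recede}, the nodes inserted into $I_j$ by the next move are at distance less than $m_j(w)$ from $w$. So $m_j(w)$ is non-increasing, hence eventually constant, and from then on the set of nodes attaining it can only shrink. Some node therefore attains it for all large $j$. This node is permanent, so it is an end of $I_j$ for all large $j$.

Repeating the argument with $w$ the vertex of this node gives a second such node. Hence the ends of $I_j$ are eventually constant. We restrict to the part of the route between them and restart the clock. This proves the claim.\medskip

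Denote the left end by $q$ and the right end by $z$. By Lemma~\ref{lem:recede}, all nodes that ever occur lie in a bounded set, of diameter $N$ say. Choose times $0=t_0<t_1<\cdots$ such that every node present after $t_{j+1}$ is an end or was inserted after $t_j$. Call a time \emph{late} if it is after $t_{N+1}$.

Fix $w\in Y$. For every inserted node $c$ not sitting at $w$, choose a parent $p$ such that $(c,p)$ recedes from $w$. Start from a node $y$ which is present at a late time and does not sit at $w$, and pass to the chosen parent for as long as possible. The distance from $w$ increases each time, so this chain has at most $N$ links. By the choice of the $t_j$, it terminates at one of the two end nodes, which we denote by $\omega_w(y)$. Lemma~\ref{lem:glue} gives
\begin{equation}\label{eq:omega}
\angle_w(y,\omega_w(y))\leq3\theta,\qquad (y|\omega_w(y))_w\geq d(w,y)-k-2\delta.
\end{equation}

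To compare chains, put a token on $y$ and run time backwards. When the insertion of the node carrying the token is undone, move the token to the chosen parent. A token moves only to an adjacent node, and insertions are undone one at a time. So two tokens never pass each other, and if they meet they stay together. Hence
\begin{equation}\label{eq:order}
\text{if $y$ is to the left of $y'$ and $\omega_w(y')=q$, then $\omega_w(y)=q$.}
\end{equation}

\noindent{\bf Claim 2.} \emph{Let $c$ be inserted at a late time, with left parent $u$ and right parent $x$. Then $d(q,c)<d(q,x)$. Moreover, $\omega_c(y)=q$ for every node $y$ which is at some time to the left of $c$ and sits at a different vertex.}\smallskip

Suppose that $\omega_c(u)=\omega_c(x)$. If \eqref{eq:I} holds, it contradicts the bound $\angle_c(u,x)\leq6\theta$ given by \eqref{eq:omega}. If \eqref{eq:II} holds, then \eqref{eq:omega} and (H1) give $(u|x)_c\geq k+7\delta$, again a contradiction. By \eqref{eq:order}, therefore, $\omega_c(u)=q$ and $\omega_c(x)=z$.

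In the case \eqref{eq:I} we get $\angle_c(q,x)>5\theta$, so $c$ lies between $q$ and $x$. In the case \eqref{eq:II} we get $(u|q)_c\geq k+8\delta$. Then $(q|x)_c\leq k+\delta$ by (H1), and $d(q,x)\geq d(q,c)+8\delta$. This proves the first statement.

For $w=c$, a token starting at $y$ never visits the node $c$. So it stays to the left of $c$ back to the moment when $c$ was inserted. At that moment it is on $u$ or to the left of $u$, and \eqref{eq:order} gives $\omega_c(y)=q$. The claim is proved.\medskip

Say that an inserted node $c$ with left parent $u$ is \emph{traced} if $u\neq z$ and $c=f(u,z)$.\medskip

\noindent{\bf Claim 3.} \emph{If the right parent of $c$ was inserted at a late time and is traced, then $c$ is traced.}\smallskip

Let $u$ and $x$ be the parents of $c$, and let $o$ be the left parent of $x$. So $c=f(u,x)$ and $x=f(o,z)$. We may assume that $x$ and $z$ are different vertices. By Claim 2,
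\[\omega_x(o)=\omega_x(u)=\omega_c(u)=q.\]

Suppose first that $x$ is a stop of $(o,z)$. Then $\angle_x(o,z)>8\theta$, while $\angle_x(o,u)\leq6\theta$ by \eqref{eq:omega}. So $\angle_x(u,z)>2\theta$. By Lemma~\ref{lem:cut}, $(u,x)$ and $(u,z)$ have the same stops at distance less than $d(u,x)$ from $u$. If $c$ is a stop of $(u,x)$, this gives $f(u,z)=c$. Otherwise $d(u,x)>n+M$, so $(u,z)$ has no stop either. By (A2), $x$ and $z$ lie in the same $(u,n)$-atom, and again $f(u,z)=c$.

Suppose now that $(o,z)$ has no stop. Then $x$ is the center of the $(o,n)$-atom $T$ containing $z$. By \eqref{eq:omega},
\begin{equation}\label{eq:qo}
(q|o)_x\geq n-k-2\delta\geq2k+8\delta.
\end{equation}
There are two possibilities.
\begin{enumerate}
\item \emph{The vertex $c$ is a stop of $(u,x)$.} As in Claim 2, $\angle_c(q,x)>5\theta$ and $d(q,c)<d(q,x)$. Lemma~\ref{lem:view}(2) with $b=q$ gives $c\neq z$ and $D_c(z)=D_c(x)$. Hence $z\in C(u,c)\subseteq U(u,c)$.\smallskip

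\item \emph{The pair $(u,x)$ has no stop.} Then $d(u,x)>n+M$. By \eqref{eq:omega}, \eqref{eq:qo} and (H1), we have $(u|o)_x\geq2k+7\delta$. Every $w\in B(u,n)$ satisfies $(w|u)_x\geq d(u,x)-n>M$, and so $(w|o)_x\geq2k+6\delta$. By Lemma~\ref{lem:view}(1), $z$ lies in the $(u,n)$-atom of $x$.

It remains to exclude a stop $y$ of $(u,z)$. Such a stop satisfies $d(u,y)\leq n+M<d(u,x)$. Lemma~\ref{lem:view}(2) with $b=u$ gives first $y\neq z$, so that $\angle_y(u,z)>8\theta$, and then $D_y(z)=D_y(x)$. Thus $y$ would be a stop of $(u,x)$, which has none.
\end{enumerate}
In both cases $f(u,z)=c$, and the claim is proved.\medskip

Now let $c$ be inserted after $t_{2N+1}$, and pass repeatedly to the right parent. By Claim 2, the distance from $q$ increases as long as the current node was inserted at a late time. By the choice of the $t_j$, we therefore reach the end $z$ after at most $N$ links, through nodes inserted at late times. A node with right parent $z$ is traced by definition. By Claim 3 and induction, $c$ is traced. So \emph{every node inserted after $t_{2N+1}$ is traced}.

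Call a step $(v,v')$ \emph{true} if $v\neq z$ and $v'=f(v,z)$, and \emph{false} otherwise. A step ending at the vertex $z$ is true. For a route, let
\[\Phi:=\sum_{(v,v')\text{ false}}d(v',z),\]
the sum being taken over its steps. Every term is positive.

Consider a move at an illegal turn $(u,v,x)$, begun after $t_{2N+1}$. Two consecutive true steps form a turn of $\nu(u,z)$, which is legal. So at least one of $(u,v)$ and $(v,x)$ is false. The inserted nodes are traced, so the only new step that can be false is the one ending at $x$. Thus the new steps contribute at most $d(x,z)$ to $\Phi$.
\begin{itemize}
\item If both old steps are false, then $\Phi$ decreases.
\item If only $(u,v)$ is false, then $d(x,z)<d(v,z)$ by \eqref{eq:descent}, and $\Phi$ decreases.
\item If only $(v,x)$ is false, then $\Phi$ does not increase. Moreover, no node is inserted: the first one would be $f(u,x)=f(u,z)=v$, and the turn would be legal. So the number of nodes decreases.
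\end{itemize}
Hence the pair formed by $\Phi$ and the number of nodes decreases lexicographically with each further move. This is impossible for an infinite sequence.
\end{proof}

\end{document}
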